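\documentclass[reqno]{amsart}
\usepackage{amssymb}

\let\eps=\varepsilon
\let\phi=\varphi
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\RP{\R{\mathrm P}}
\def\SL{\mathrm{SL}}
\def\conj{\overline}
\def\ddbar{\partial\bar\partial}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{splitthm}{Theorem}[mainthm]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Homogeneous boundaries of Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that every compact subset of the three-dimensional affine quadric
has a neighbourhood biholomorphic to a domain in $\C^3$. This completes the
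classification of compact simply connected homogeneous real hypersurfaces in $\C^n$
begun by Morimoto and Nagano in 1963. Stein domains with locally homogeneous real analytic
boundaries are also described, with no assumption on the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Homogeneous real hypersurfaces are plentiful as long as one looks at germs.
Those in $\C^2$ were listed by \'Elie Cartan~\cite{Ca}, and the list for $\C^3$
is much longer~\cite{Lo}. However, very few of these germs can be closed up to a
compact hypersurface in~$\C^n$. (Throughout the paper, $n\ge 2$.)

The basic global result was obtained by Morimoto and Nagano~\cite{MN} in 1963.
Consider the affine quadric $Q^n=\{z\in\C^{n+1}: z_1^2+\dots+z_{n+1}^2=1\}$
and the hypersurfaces
$$
M^n_t=\{z\in Q^n: |z_1|^2+\dots+|z_{n+1}|^2=t\},\qquad t>1.
$$
They are orbits of $\mathrm{SO}(n+1)$ and are pairwise inequivalent. According to~\cite{MN},
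a compact simply connected homogeneous real analytic hypersurface in $\C^n$
is CR-equivalent either to the sphere or to one of the $M^n_t$ with $n=3$ or~$7$.
The problem left open was to decide which of these hypersurfaces do embed in~$\C^n$.

This problem was studied in a series of papers by Alexander Isaev. He showed in~\cite{Is1}
that the case $n=7$ does not occur. On the other hand, $M^3_t$ embeds in $\C^3$ when $t$ is close
to~$1$, because one can complexify the totally real embedding of $S^3$ found by Ahern and
Rudin~\cite{AR}. The best previous result known to us is in~\cite{Is2}: the hypersurface
$M^3_t$ can be immersed in $\C^3$ for every~$t$, and embedded for $1<t<\sqrt5/2\approx 1.118$.

Here we finish the classification, under weaker hypotheses. Call a real analytic
hypersurface {\it locally homogeneous\/} if its germs at any two points are biholomorphically
equivalent, and {\it homogeneous\/} if its global CR-automorphisms act transitively on it.

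\begin{mainthm}\label{mainA}
Let $D\subset\C^n$ be a simply connected bounded domain with connected, real analytic and
locally homogeneous boundary. Then either $\partial D$ is CR-equivalent to the unit sphere,
or $n=3$ and $\partial D$ is CR-equivalent to $M^3_t$ for some $t>1$.
Every value $t>1$ occurs.
\end{mainthm}

A simply connected compact hypersurface in $\C^n$ bounds a simply connected domain, so this
answers the question of Morimoto and Nagano. The theorem is a combination of two statements
of rather different nature. The first one describes locally homogeneous boundaries of
arbitrary topology in terms of Grauert tubes (see \S 2.1 for the notation).

\begin{splitthm}\label{local}
Let $D$ be a relatively compact domain in a Stein manifold. Suppose that $\partial D$ is
connected, real analytic and locally homogeneous. Then either $\partial D$ is spherical and $D$
is covered by the unit ball, or $\conj D$ is biholomorphic to the closure of a Grauert tube $T^rN$,
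$0<r<r_{\max}(N)$, over a compact Riemannian manifold $N$ which is flat or locally symmetric of rank one.
\end{splitthm}

The earlier results in this direction~\cite{MN},\cite{Ro},\cite{BS} concern globally homogeneous
hypersurfaces, for which there is a group acting from the outset. In Theorem~\ref{local}, the
local symmetries of the boundary may become multiple-valued when continued along it. We deal with them
using the idea of Nemirovski and Shafikov~\cite{NS}. They observed that Kerner's theorem~\cite{Ke}
on the envelopes of holomorphy of coverings carries such multiple-valued maps into the interior,
where they become single-valued on the universal covering. This produces a large group acting
on that covering, and the rest of the proof adapts the analysis of orbits in~\cite{MN}
to non-compact groups.

The second statement is the missing embedding theorem.

\begin{splitthm}\label{embed}
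Every relatively compact domain in $Q^3\cong\SL_2(\C)$ is biholomorphic to a domain in~$\C^3$.
\end{splitthm}

Here too it pays to work with the interior rather than the boundary and to allow
multiple-valued maps. We realize the whole quadric as a Riemann domain over $\C^3$ with
infinitely many sheets. The projection is given by an explicit formula involving Euler's
$\Gamma$-function and a parameter, and as the parameter grows, any given compact set
ends up in a single sheet.

The projection is equivariant with respect to a circle action. This allows us to embed
cyclic quotients of $M^3_t$ and to drop simple connectivity from the classification
in all dimensions but one.

\begin{mainthm}\label{mainB}
Up to CR-equivalence, the compact connected homogeneous real analytic hypersurfaces
in $\C^n$, $n\ne 7$, are precisely the unit sphere and, if $n=3$, the hypersurfaces
$M^3_t$ and $M^3_t/{\pm1}$ for all $t>1$. In $\C^7$, the only candidates other than
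the sphere are the hypersurfaces $M^7_t/{\pm1}$.
\end{mainthm}

The new part of Theorem~\ref{mainB} is the existence of the embeddings. The restrictions
are essentially contained in~\cite{MN},\cite{Ro},\cite{BS}, and we derive them along the way.
We do not determine the values of $t$ for which $M^7_t/{\pm1}$ embeds in~$\C^7$.

\subsection*{Organization of the paper.}
Section~2 collects known facts about Grauert tubes, the continuation of local equivalences,
and automorphism groups. The embeddings are constructed in Section~3, which is
elementary and can be read independently; Theorem~\ref{embed} is proved in~\S 3.2.
In Section~4 we prove Theorem~\ref{local} and then deduce Theorems~\ref{mainA} and~\ref{mainB}.

\section{Generalities on tubes and coverings}

\subsection{Grauert tubes}
Let $N$ be a real analytic Riemannian manifold of dimension $n$ which is compact or is
a regular Riemannian covering of a compact one. Set $T^rN=\{\xi\in TN:|\xi|<r\}$.
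A complex structure on $T^rN$ is called {\it adapted\/} if the map
\begin{equation}\label{leaf}
\sigma+i\tau\longmapsto \tau\,\dot c(\sigma),\qquad |\tau|<r,
\end{equation}
is holomorphic for every unit speed geodesic~$c$. With this structure, $T^rN$ is called
a {\it Grauert tube}.

The following facts are due to Guillemin--Stenzel~\cite{GS}, Lempert--Sz\H oke~\cite{LS}
and Sz\H oke~\cite{Sz}. The adapted structure is unique, so that the differentials of
isometries of $N$ act on the tube holomorphically. It exists precisely when $r$ does not exceed
a certain number $r_{\max}(N)\in(0,\infty]$, which is the same for $N$ and its coverings. The zero section
is totally real, the function $|\xi|^2$ is real analytic and strictly plurisubharmonic,
and $(\ddbar|\xi|)^n=0$ outside the zero section. The last two properties
characterize Grauert tubes:

\begin{thm}[Lempert--Sz\H oke~\cite{LS}]\label{LSthm}
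Let $D$ be a connected complex manifold of dimension $n$ and let $\psi:D\to[0,r)$, $0<r\le\infty$,
be a proper surjective function. Suppose that $\psi^2$ is smooth and strictly plurisubharmonic,
that $N=\{\psi=0\}$ is a submanifold of real dimension~$n$, and that $(\ddbar\psi)^n=0$ on
$D\setminus N$. Then there is a biholomorphism $D\to T^rN$ which is the identity on $N$ and takes
$\psi$ to~$|\xi|$. Here the metric on $N$ is induced by the suitably normalized K\"ahler
metric with potential~$\psi^2$.
\end{thm}

In particular, the metric on $N$ is determined by the germ of $\psi$ along~$N$.

\subsection{Tubes over isotropic spaces}
A connected Riemannian manifold of dimension $n\ge 2$ will be called {\it isotropic\/} if its
isometry group is transitive on the unit tangent bundle. Such manifolds are also known as two-point
homogeneous spaces.

\begin{thm}\label{isotropic}
Let $N$ be an isotropic Riemannian manifold.
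\begin{itemize}
\item[(1)] $N$ is a Euclidean space or a symmetric space of rank one
{\rm (}Wang, Tits; see \cite[\S 8.12]{Wo}{\rm )}.
\item[(2)] If $N$ is Euclidean or compact, then $r_{\max}(N)=\infty$ {\rm (}\cite{PW},\cite{Sz}{\rm )}.
\item[(3)] In the remaining cases, $r_{\max}(N)<\infty$ and the tube of maximal radius
is biholomorphic to a bounded symmetric domain {\rm (}\cite{BHH}{\rm )}.
\end{itemize}
\end{thm}

\begin{exm}[Spheres and projective spaces]\label{sphere}
For the unit sphere $S^n\subset\R^{n+1}$, the map
$$
T_xS^n\ni\xi\longmapsto x\cosh|\xi|+i\,\xi\,\frac{\sinh|\xi|}{|\xi|}
$$
is a biholomorphism of $TS^n$ onto~$Q^n$. It takes the boundary of $T^rS^n$ to $M^n_t$
with $t=\cosh 2r$. Accordingly, the boundary of $T^r\RP^n$ is $M^n_t/{\pm1}$.
\end{exm}

If a tube embeds in $\C^n$, then its zero section becomes a totally real submanifold
there. The resulting topological restrictions are well known.

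\begin{lem}\label{totreal}
A compact isotropic manifold of dimension $n\ge 2$ admitting a totally real embedding in $\C^n$
is $S^3$, $\RP^3$ or~$\RP^7$.
\end{lem}

\begin{proof}
For such an embedding, $TN\otimes\C$ is trivial and the normal bundle is isomorphic to~$TN$.
The normal Euler class of an embedded closed oriented submanifold of a Euclidean space is zero.
Hence $\chi(N)=0$ if $N$ is orientable, which excludes the complex and quaternionic projective
spaces and the Cayley plane. The sphere $S^n$ has a totally real embedding in $\C^n$ only
for $n=1,3$; see \cite[\S 2.4.5]{Gr} and~\cite{SZ}. Finally, the complexified tangent bundle of
$\RP^n$ represents $n+1$ times a generator of the cyclic group $\widetilde K(\RP^n)$ of order
$2^{[n/2]}$, see~\cite{Ad}. For $n\ge 2$, this order divides $n+1$ only if $n=3$ or~$7$.
\end{proof}

\subsection{Continuation of local equivalences}
In this subsection, $D$ and $D'$ are relatively compact strictly pseudoconvex domains with
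real analytic boundaries in Stein manifolds. Any biholomorphism $D\to D'$ extends
biholomorphically to a neighbourhood of~$\conj D$. This follows from Fefferman's theorem
(see~\cite{BBC} for Stein manifolds) and the Lewy--Pinchuk reflection principle~\cite{Pi1}.

In the opposite direction, a germ of an equivalence between non-spherical boundaries can be continued
along every path in $\partial D$ by the theorems of Pinchuk~\cite{Pi2} and
Vitushkin--Ezhov--Kruzhilin~\cite{VEK}. One gets a map on the universal covering of an inner collar
of the boundary. By Kerner's theorem~\cite{Ke}, the envelope of holomorphy of this covering
is the universal covering of~$D$. This is the mechanism behind the following result.

\begin{thm}[Nemirovski--Shafikov~\cite{NS}]\label{NSthm}
\leavevmode
\begin{itemize}
\item[(1)] The universal covering of $D$ is the unit ball if and only if $\partial D$ is spherical,
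that is, locally equivalent to the unit sphere.
\item[(2)] Suppose that $\partial D$ and $\partial D'$ are not spherical, and let $\conj Y$ and $\conj{Y'}$
be the universal coverings of $\conj D$ and~$\conj{D'}$. Then every germ of a biholomorphic map taking
$\partial Y$ to $\partial Y'$ extends to a biholomorphism $\conj Y\to\conj{Y'}$.
\end{itemize}
\end{thm}

\subsection{Automorphism groups}
Every covering $Y$ of a relatively compact domain in a Stein manifold is Kobayashi hyperbolic.
Therefore, $\Aut(Y)$ is a Lie group acting on $Y$ properly and real analytically~\cite{Ko}.
In particular, its orbits are closed real analytic submanifolds and the slice theorem applies
to them. We shall need two characterizations of the ball.

\begin{thm}[Wong--Rosay theorem for manifolds~\cite{GKK}]\label{WR}
Let $Y$ be a domain in a complex manifold. If an orbit of $\Aut(Y)$ accumulates at a smooth strictly
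pseudoconvex boundary point, then $Y$ is biholomorphic to the ball.
\end{thm}

\begin{thm}[Greene--Krantz~\cite{GK}]\label{GKthm}
Let $Y$ be a connected non-compact complex manifold. If a compact group of automorphisms of $Y$
fixes a point and is transitive on the real tangent directions at this point, then $Y$
is biholomorphic to the ball or to~$\C^n$.
\end{thm}

\section{The affine quadric as a domain over $\C^3$}

\subsection{An entire map of $\C^2$}
Let $\gamma(s)=1/\Gamma(s)$. This is an entire function vanishing exactly at $s=0,-1,-2,\dots$
and satisfying
\begin{equation}\label{gamma}
\gamma(1)=1,\qquad \gamma(s)=s\,\gamma(s+1),\qquad s\,\gamma(1-s)\,\gamma(1+s)=\frac{\sin\pi s}{\pi}.
\end{equation}
For a point $(u,v)\in\C^2$, we always write $a=uv$. Fix $R>0$ and define the entire map
$F_R(u,v)=(x,y)$ by
\begin{equation}\label{xy}
x=u\,\gamma(1-a)\,R^{-2a},\qquad y=v\,\gamma(1+a)\,R^{2a}e^{\pi i a}.
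\end{equation}
The last identity in \eqref{gamma} gives
\begin{equation}\label{product}
1+2\pi i\,xy=e^{2\pi i a}.
\end{equation}
Up to normalization, \eqref{xy} are the classical expressions for the Stokes multipliers of the
parabolic cylinder equation (see, e.\,g., \cite{FIKN}). What matters for us is that $x$ is divisible
by $u(1-uv)$, a polynomial familiar from Wermer's example of a non-Runge domain~\cite{We},
and that $F_R$ is nevertheless injective on a large set.

\begin{lem}\label{plane}
The map $F_R$ is injective on the bidisc $\{|u|<R,\ |v|<R\}$.
\end{lem}

\begin{proof}
Note first that $\gamma(1-a)$ and $\gamma(1+a)$ are both non-zero unless $a$ is a non-zero integer,
in which case exactly one of them vanishes. It follows that $F_R$ is injective on each level set of~$a$.
Indeed, $u$ and $v$ can be read off from \eqref{xy} if $a$ is not a non-zero integer; otherwise one of them can,
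and the other is found from $uv=a\ne0$. It also follows that $F_R(u,v)=(0,0)$ only if $u=v=0$.

Suppose now that two different points $(u,v)$ and $(u',v')$ of the bidisc have the same image
$(x,y)=(x',y')$, and put $a'=u'v'$. By the above, this image is not the origin and $a\ne a'$.
By \eqref{product}, the difference $m=a-a'$ is an integer, and we may assume that $m\ge 1$. Set
$$
P=\prod_{j=1}^{m-1}(j-a),\qquad c=-\,u\,v'\,P\,R^{-2m},
$$
where the empty product is~$1$. Apply the functional equation in \eqref{gamma} $m$ times.
Since $m-a=-u'v'$ and $m+a'=uv$, we obtain
\begin{align*}
\gamma(1-a)&=(1-a)\cdots(m-a)\,\gamma(1-a')=-\,u'v'\,P\,\gamma(1-a'),\\
\gamma(1+a')&=(1+a')\cdots(m+a')\,\gamma(1+a)=(-1)^{m-1}\,uv\,P\,\gamma(1+a).
\end{align*}
Substituting this in \eqref{xy} and using $e^{\pi i a'}=(-1)^me^{\pi i a}$, we find that
$$
x=c\,x'\qquad\text{and}\qquad y'=c\,y.
$$
As $(x,y)=(x',y')\ne(0,0)$, we must have $c=1$.

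On the other hand, each factor $j-a$ of $P$ lies on the segment joining $-a$ to $m-a=-a'$. Both
ends of this segment have modulus less than~$R^2$, so $|P|\le R^{2(m-1)}$. Since $|uv'|<R^2$,
it follows that $|c|<1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{embed}}
In the coordinates
$$
u=z_1+iz_2,\quad v=z_1-iz_2,\quad p=z_3+iz_4,\quad q=-z_3+iz_4,
$$
the quadric $Q^3$ is the group $\SL_2(\C)=\{uv-pq=1\}$, and
\begin{equation}\label{norm}
|u|^2+|v|^2+|p|^2+|q|^2=2\,(|z_1|^2+\dots+|z_4|^2).
\end{equation}
Define a holomorphic map $\Phi_R=(p,y,w):Q^3\to\C^3$ by the formula
\begin{equation}\label{Phi}
\Phi_R(u,v,p,q)=\left(p,\ \ \frac{v\,R^{2uv}\,e^{\pi i uv}}{\Gamma(1+uv)},\ \
\frac{q\,u\,R^{-2uv}}{\Gamma(2-uv)}\right).
\end{equation}

\begin{prop}\label{inj}
The map $\Phi_R$ is a biholomorphism of the open set
$$
\Omega_R=\{(u,v,p,q)\in Q^3: |u|<R,\ |v|<R\}
$$
onto an open subset of~$\C^3$.
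\end{prop}

\begin{proof}
Since $pq=a-1$ on the quadric, we have
\begin{equation}\label{pw}
pw=(a-1)\,\gamma(2-a)\,u\,R^{-2a}=-x.
\end{equation}
Thus, the value of $\Phi_R$ at a point of $\Omega_R$ determines $F_R(u,v)$, and hence
$u$ and $v$ by Lemma~\ref{plane}. It obviously determines~$p$. If $p\ne0$, then $q=(uv-1)/p$.
If $p=0$, then $uv=1$, so that $w=quR^{-2}$ and $q=R^2vw$. This shows that $\Phi_R$ is injective
on~$\Omega_R$. An injective holomorphic map between manifolds of the same dimension is
biholomorphic onto its image.
\end{proof}

The sets $\Omega_R$ exhaust the quadric, and Theorem~\ref{embed} follows. By~\eqref{norm},
the map $\Phi_R$ embeds $M^3_t$, together with the domain that it bounds, as soon as $R^2>2t$.\qed

\begin{rem}[The Riemann domain]
It follows from \eqref{xy} and \eqref{product} that $dx\wedge dy=e^{2\pi i a}\,du\wedge dv$. Hence, by \eqref{pw},
$$
dp\wedge dy\wedge dw=e^{2\pi i a}\,\frac{dp\wedge du\wedge dv}{p}.
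$$
The fraction on the right is the standard nowhere vanishing volume form on~$Q^3$. Therefore,
$\Phi_R$ is locally biholomorphic everywhere and makes $Q^3$ a Riemann domain over~$\C^3$.
There are infinitely many sheets because $F_R(u,-m/u)=(uR^{2m}/m!,\,0)$ for all $u\ne 0$ and
all integers $m\ge0$.
\end{rem}

\subsection{Cyclic quotients}
The group $\Z_k$ of $k$-th roots of unity, $k\ge 2$, acts on $Q^3$ by
$$
\theta\cdot(u,v,p,q)=(\theta u,\ \theta^{-1}v,\ \theta p,\ \theta^{-1}q).
$$
This action is free and preserves $M^3_t$ and~$\Omega_R$. For $k=2$, it is the action of~$\pm1$.
The quotient $X_k=Q^3/\Z_k$ is a Stein manifold.

\begin{prop}\label{cyclic}
Every relatively compact domain in $X_k$ is biholomorphic to a domain in~$\C^3$.
\end{prop}

\begin{proof}
The components of $\Phi_R$ are transformed by the rule $(p,y,w)\mapsto(\theta p,\theta^{-1}y,w)$.
The functions $p$ and $y$ have no common zeros, since $p=0$ implies $uv=1$ and then $y=-R^2v\ne 0$.
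Let $h(\zeta)=\zeta_1\zeta_2-\zeta_3^k$ and consider the smooth surface
$H=\{\zeta\in\C^3\setminus\{0\}:h(\zeta)=0\}$. The invariants $(p^k,y^k,py)$ identify
$(\C^2\setminus\{0\})/\Z_k$ with~$H$. They also define a holomorphic map $g:X_k\to H$, and
Proposition~\ref{inj} shows that
$$
(g,w):\Omega_R/\Z_k\longrightarrow H\times\C
$$
is an embedding.

It remains to replace the factor $\C$ by a direction transverse to $H$ in~$\C^3$. Since $X_k$
is Stein, there are holomorphic functions $\nu_1,\nu_2$ on $X_k$ such that $y^k\nu_1+p^k\nu_2=1$.
The map $\nu=(\nu_1,\nu_2,0)$ then satisfies $dh_g(\nu)=1$. Set
$$
\Psi_\eps=g+\eps\,w\,\nu:X_k\to\C^3.
$$
Let $L\subset X_k$ be a compact smoothly bounded domain containing the given one, and choose
$R$ so that $L\subset\Omega_R/\Z_k$. Let $\Pi$ be a smooth retraction of a tubular neighbourhood
of $H$ onto~$H$. As $\eps\to0$, the maps
$$
\bigl(\Pi\circ\Psi_\eps,\ \eps^{-1}\,h\circ\Psi_\eps\bigr):L\longrightarrow H\times\C
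$$
converge to the embedding $(g,w)$ in the $C^1$-topology, by Taylor's formula. Hence they are injective
for small $\eps\ne 0$. Then the holomorphic map $\Psi_\eps$ is injective on $L$ as well.
\end{proof}

\section{Classification of homogeneous boundaries}

\subsection{Coverings with an orbit of codimension one}
Let $D$ be a relatively compact strictly pseudoconvex domain with real analytic boundary in a Stein
manifold of dimension~$n$. Let $\pi:Y\to D$ be either the universal covering or the identity map.
Put $G=\Aut(Y)$ and let $\Delta\subset G$ be the group of deck transformations.

\begin{prop}\label{orbits}
Suppose that $Y$ is not biholomorphic to the ball and that $G$ has an orbit of real dimension
at least $2n-1$. Then there is an isotropic Riemannian manifold $N$, on which $\Delta$ acts freely,
cocompactly and isometrically, such that $\conj D$ is biholomorphic to the closure
of $T^r(N/\Delta)$ for some $r<r_{\max}(N)$.
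\end{prop}

We keep these hypotheses until the end of the subsection. The proof is preceded by two lemmas.

\begin{lem}\label{average}
There is a smooth negative $G$-invariant strictly plurisubharmonic function $\phi$ on $Y$ such that
the induced function on $D$ tends to zero at~$\partial D$.
\end{lem}

\begin{proof}
The covering $\pi$ extends over a neighbourhood of $\conj D$, which exhibits $Y$ as a domain with
strictly pseudoconvex boundary in a complex manifold. Fix $y_0\in Y$. If $\pi(Gy_0)$ accumulated at a point
of $\partial D$, then the $\Delta$-invariant set $Gy_0$ would accumulate at a point of $\partial Y$,
contrary to Theorem~\ref{WR}. Hence $Gy_0\subset\Delta L_0$ for a compact set $L_0\subset Y$.
The set $C=\{g\in G:gy_0\in L_0\}$ is compact because the action is proper, and $G=\Delta C$.
Thus $\Delta$ is a cocompact discrete subgroup of~$G$, and so the space $\Delta\backslash G$ carries
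a right-invariant probability measure~$\mu$.

Let $\rho$ be a smooth defining function for $D$ which is strictly plurisubharmonic in a neighbourhood
of~$\conj D$. The function
$$
\phi(y)=\int_{\Delta\backslash G}\rho(\pi(gy))\,d\mu(g)
$$
is smooth, negative, $G$-invariant and strictly plurisubharmonic. Given $\delta>0$, choose a compact set
$L\subset Y$ with $\pi(L)\supset\{\rho\le-\delta\}$. If $\pi(y)$ lies outside the compact set $\pi(CL)$,
then $y\notin\Delta CL=GL$. Consequently, $\rho(\pi(gy))>-\delta$ for all $g\in G$, and $\phi(y)>-\delta$.
\end{proof}

We equip $Y$ with the $G$-invariant K\"ahler metric $\omega=i\ddbar\phi$ and put $c_0=\min\phi$.
The induced function $D\to[c_0,0)$ is proper.

\begin{lem}\label{centre}
The critical set of $\phi$ is $N=\{\phi=c_0\}$. It is a connected totally real $G$-orbit of
dimension~$n$, and $G$ is transitive on its unit tangent bundle. Every level set of $\phi$ is
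a single $G$-orbit.
\end{lem}

\begin{proof}
There are no open orbits because $\phi$ is not constant on any open set. The vector fields generating
the action are real analytic, so the orbits of dimension $2n-1$ fill a dense subset of~$Y$.

Let $o$ be any critical point of $\phi$. Denote by $K$ its stabilizer, by $W$ the tangent space to
its orbit, and by $J$ the complex structure on $T_oY$. The whole orbit is critical, so $W$ lies in the kernel
of the real Hessian $S$ of $\phi$ at~$o$. Strict plurisubharmonicity means that
\begin{equation}\label{hess}
S(\xi,\xi)+S(J\xi,J\xi)>0\qquad\text{for all }\xi\ne0.
\end{equation}
Therefore $W\cap JW=0$, and the space $V=T_oY/W$ has dimension at least $n\ge2$. By the slice theorem,
an invariant neighbourhood of $Go$ is modelled on $G\times_KV$. Hence the compact group $K$ has an orbit
of codimension one in~$V$. This orbit is open and closed in a sphere, so $K$ is transitive on
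the spheres in~$V$. The $K$-invariant form induced by $S$ on $V$ is then a multiple of the scalar
product, and this multiple is positive by~\eqref{hess}.

We have shown that every critical orbit is a non-degenerate manifold of local minima.
Since $\phi$ is proper on $D$, each trajectory of the descending gradient flow converges to a critical
point in $D$, and therefore the same is true in~$Y$. The basins of attraction of the components of the critical set
are open and disjoint, and they cover the connected manifold~$Y$. So the critical set is connected and equals $N$.
Each critical orbit is open and closed in it, whence $N=Go$.

For $c$ slightly larger than $c_0$, the level set $\{\phi=c\}$ is a single orbit by the slice theorem.
The flow of the invariant vector field $\nabla\phi/|\nabla\phi|^2$ carries it equivariantly
onto all other regular level sets, so they are orbits too.

If $W=0$, then $Y$ is the ball or $\C^n$ by Theorem~\ref{GKthm}. The first is excluded by assumption and the
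second by hyperbolicity. Thus, the image of $JW$ in $V$ is a non-zero $K$-invariant subspace, and must be all
of~$V$. In other words, $J$ induces an isomorphism $W\to V$ of representations of~$K$.
It follows that $\dim N=n$ and $K$ is transitive on the unit sphere in~$W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{orbits}]
The metric induced on $N$ is $G$-invariant and hence real analytic. It is isotropic by Lemma~\ref{centre}.
The quotient $N_0=N/\Delta$ is a compact real analytic totally real submanifold of $D$
of dimension~$n$. By the uniqueness of complexification, the inclusion of $N_0$ extends to an open holomorphic
embedding $T^\eps N_0\to D$ for a small $\eps>0$. Let $\iota:T^\eps N\to Y$ be its lift extending the inclusion
of~$N$. For $g\in G$, the holomorphic maps $g\circ\iota$ and $\iota\circ d(g|_N)$ agree on $N$, and so
they coincide.

Consequently, the function $|\xi|\circ\iota^{-1}$ is $G$-invariant. By Lemma~\ref{centre},
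it has the form $\beta(\phi)$, where $\beta$ is continuous on an interval $[c_0,c_1)$, vanishes at~$c_0$,
and is smooth with $\beta'>0$ on $(c_0,c_1)$. For the same reason, $|\partial\phi|^2_\omega=b(\phi)$
for a smooth positive function $b$ on the whole interval $(c_0,0)$. The eigenvalues of the form
$$
i\ddbar\,\beta(\phi)=\beta'(\phi)\,\omega+\beta''(\phi)\,i\partial\phi\wedge\bar\partial\phi
$$
with respect to $\omega$ are $\beta'$ on $\ker\partial\phi$ and $\beta'+b\beta''$ on its orthogonal
complement. The Monge--Amp\`ere equation for $|\xi|$ therefore reads
$$
\beta'+b\,\beta''=0.
$$
This is a non-singular linear equation of the first order for $\beta'$ on $(c_0,0)$. Hence $\beta$ extends
to a solution on this whole interval, and $\beta'$ remains positive.

Let $r=\lim_{c\to0}\beta(c)$. The function $\psi=\beta(\phi)$ descends to a proper surjection $D\to[0,r)$.
Outside $N_0$, the form $i\ddbar\psi$ is non-negative, has rank $n-1$, and is positive on $\ker\partial\psi$.
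So $(\ddbar\psi)^n=0$ and
$$
i\ddbar\psi^2=2\psi\,i\ddbar\psi+2\,i\partial\psi\wedge\bar\partial\psi>0
$$
there. Near $N_0$, we have $\psi^2=|\xi|^2$. By Theorem~\ref{LSthm}, $D$ is biholomorphic to $T^rN_0$
by a map fixing~$N_0$, and so $Y$ is biholomorphic to~$T^rN$.

The radius $r$ is finite, since otherwise \eqref{leaf} would give non-constant entire curves in~$D$.
If $r$ were equal to $r_{\max}(N)$, then $Y$ would be homogeneous by Theorem~\ref{isotropic}, whereas
$G$ has no open orbits. Hence $r<r_{\max}(N)$. The tube $T^rN_0$ is then a strictly pseudoconvex domain with
real analytic boundary in a larger Stein tube, and the biholomorphism extends to the closures (see~\S 2.3).
\end{proof}

\subsection{Proof of Theorem~\ref{local}}
The domain $D$ is strictly pseudoconvex at a point where a strictly plurisubharmonic function on the ambient
manifold attains its maximum over~$\conj D$. By local homogeneity, the Levi form is non-degenerate everywhere
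on the connected hypersurface~$\partial D$. Thus $D$ is strictly pseudoconvex, and therefore Stein.
If $\partial D$ is spherical, then $D$ is covered by the ball by Theorem~\ref{NSthm}(1).

Suppose that $\partial D$ is not spherical. By the same theorem, the universal covering $Y$ of $D$ is not
the ball. Pick a point $x\in\partial Y$. By a theorem of Zaitsev~\cite{Za}, a locally homogeneous real analytic
CR-manifold admits a transitive local Lie group of real analytic CR-automorphisms near each of its points.
So there are holomorphic vector fields $Z_1,\dots,Z_{2n-1}$ near $x$ whose real parts are tangent to $\partial Y$
and span $T_x\partial Y$. Let $f^j_s$ denote the flows of these real parts. For small
$s=(s_1,\dots,s_{2n-1})$, the maps
$$
f_s=f^1_{s_1}\circ\dots\circ f^{2n-1}_{s_{2n-1}}
$$
are local equivalences of $\partial Y$ defined on a fixed neighbourhood $U\ni x$ such that $U\cap Y$ is connected.
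By Theorem~\ref{NSthm}(2), each $f_s$ coincides on $U\cap Y$ with an automorphism of~$Y$.
If $y\in U\cap Y$ is close to $x$, then the map $s\mapsto f_s(y)$ has rank $2n-1$ at the origin, and it takes
values in the orbit of $y$ under $\Aut(Y)$. Hence this orbit has dimension at least $2n-1$.
The result now follows from Proposition~\ref{orbits} and Theorem~\ref{isotropic}(1).\qed

\begin{cor}
A germ of a real analytic hypersurface occurs on a connected locally homogeneous real analytic boundary
of a relatively compact domain in a Stein manifold if and only if it is spherical or is a germ of $\partial T^rN$, where
$N$ is a Euclidean space or a symmetric space of rank one and $0<r<r_{\max}(N)$.
\end{cor}

\begin{proof}
Necessity is contained in Theorem~\ref{local}. Conversely, each such $N$ covers a compact Riemannian
manifold $N_0$, by Borel's theorem~\cite{Bo} in the case of negative curvature. The isometries of $N$ act transitively
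on $\partial T^rN$, so the boundary of $T^rN_0$ is locally homogeneous and has the required germ.
\end{proof}

\subsection{Proofs of Theorems~\ref{mainA} and~\ref{mainB}}
Let $D\subset\C^n$ be as in Theorem~\ref{mainA}, and apply Theorem~\ref{local}. In the spherical case,
$D$ is biholomorphic to the ball and $\partial D$ is equivalent to the sphere by~\S 2.3. Otherwise, $\conj D$
is a closed tube over a compact simply connected manifold $N$, which must be a symmetric space of rank one.
The zero section is totally real in~$\C^n$. By Lemma~\ref{totreal}, $N=S^3$, and so $\partial D$ is equivalent
to some $M^3_t$ by Example~\ref{sphere}. Conversely, for every $t>1$ and $R^2>2t$, the map \eqref{Phi}
takes the tube bounded by $M^3_t$ to a simply connected bounded domain in $\C^3$ with real analytic
boundary equivalent to~$M^3_t$. This proves Theorem~\ref{mainA}.

Let now $M\subset\C^n$ be a compact connected homogeneous real analytic hypersurface. It bounds a domain $D$,
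which is strictly pseudoconvex by the argument in~\S 4.2. If $D$ is biholomorphic to the ball, then $M$ is equivalent to the sphere.
Assume that this is not so. The CR-automorphisms of $M$ form a Lie transformation group~\cite{CM}, and its
generating vector fields span the tangent spaces of~$M$ by transitivity. By the Hartogs--Bochner theorem, these fields
are real parts of holomorphic vector fields on $D$ that are smooth up to the boundary. Being tangent to~$M$,
they are complete on~$D$. Hence $\Aut(D)$ has orbits of dimension at least $2n-1$ near~$M$.

Proposition~\ref{orbits} with $Y=D$ shows that $\conj D$ is a closed tube over a compact isotropic manifold.
By Lemma~\ref{totreal} and Example~\ref{sphere}, $M$ is equivalent to $M^3_t$, $M^3_t/{\pm1}$ or $M^7_t/{\pm1}$.
The hypersurfaces of the first two families are homogeneous under $\mathrm{SO}(4)$, and all of them embed
in $\C^3$ by Theorem~\ref{embed} and Proposition~\ref{cyclic}. This proves Theorem~\ref{mainB}.\qed

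\begin{exm}[Local but not global homogeneity]
For $k\ge3$ and any $t>1$, the hypersurface $M^3_t/\Z_k$ is locally equivalent to $M^3_t$ and embeds
in $\C^3$ by Proposition~\ref{cyclic}. Its fundamental group is $\Z_k$, so it is not homogeneous
by Theorem~\ref{mainB}. It bounds a Grauert tube over a lens space, and its local symmetries act
transitively only after passing to the universal covering of that tube.
\end{exm}

\end{document}
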